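\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The metric Zariski conjecture for isolated singularities of large multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an isolated hypersurface singularity in $\C^n$ of multiplicity at least $2n-2$ has the same multiplicity as every hypersurface germ which is ambient bi-Lipschitz equivalent to it. So, in every dimension, the metric form of Zariski's multiplicity conjecture holds for isolated singularities, except possibly for finitely many values of the multiplicity. The tangent cone is arbitrary and the homeomorphism need not be subanalytic.
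\end{abstract}

\section{Introduction}

A first test for a notion of equisingularity is whether it preserves the multiplicity. Whitney regularity passes this test. For families of generically reduced curves, J. Fern\'andez de Bobadilla, J. Snoussi and M. Spivakovsky \cite{FSS} showed that it is equivalent to Zariski's discriminant criterion. Their example $(t^3,t^5,at^2)$ shows that topological triviality fails the test in higher codimension.

For hypersurfaces, O. Zariski \cite{Zar} asked whether the embedded topological type determines the multiplicity. The answer is positive for families of isolated singularities \cite{FP}. For pairs of germs, counterexamples with isolated singularities have recently been announced \cite{OAI}. This leaves the \emph{metric Zariski conjecture}: the multiplicity of a hypersurface should be preserved by bi-Lipschitz homeomorphisms of $(\C^n,0)$. The analogous statement in arbitrary codimension is true for surfaces \cite{FFS} and false from dimension three on \cite{BFSV}.

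The metric conjecture was proved for $n=3$ by A. Fernandes and J.E. Sampaio \cite{FS}, and for multiplicity two by these authors and Z. Jelonek \cite{FJS}. The closest result to ours is due to Sampaio \cite{Sam26}. It covers the case where the components of the tangent cone have singular loci of dimension at most two, and hence the case $n=4$. These proofs go through the tangent cone. Its degree is read from the monodromy when a certain Euler characteristic is non-zero. Otherwise one needs the degrees of its singular strata, and beyond dimension two such degrees are not bi-Lipschitz invariants.

Our main result, Theorem \ref{main}, is that \emph{the metric conjecture holds in every dimension $n$ for isolated singularities of multiplicity at least $2n-2$}. We do not settle the whole conjecture: non-isolated singularities, and pairs of isolated ones with both multiplicities between $3$ and $2n-3$, are not covered.

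The proof uses all the scales of the singularity. Let $\varphi$ be an equivalence between $f=0$ and $g=0$, and suppose that $f$ has the larger multiplicity. We specialize to the tangent space the rank one local system with generic monodromy on the complement of the hypersurface. The result has a non-zero direct summand coming from the region where $|f|$ is much smaller than $|g\circ\varphi|$. For topological reasons its Euler characteristic on $\P^{n-1}$ vanishes. On the other hand, we prove a conservation law for the non-unipotent monodromy in that region. It forces the Euler characteristics of the linear sections of the summand to grow, and the two facts are incompatible.

We use the tangent map of a bi-Lipschitz homeomorphism \cite{Sam16}, the Mellin transform of constructible sheaves \cite{Sab,GL} and ultraproducts of sheaves, for which see \cite[Appendix A]{AIKL}. The idea of examining a singularity on all infinitesimal balls is taken from \cite{Hal}.

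\section{Homeomorphisms between cones}

We write $m(f)$ for the multiplicity at the origin of a holomorphic germ $f$.

\begin{definition}
Two reduced germs $f,g:(\C^n,0)\to(\C,0)$ are \textbf{ambient bi-Lipschitz equivalent} if a germ of bi-Lipschitz homeomorphism $\varphi$ of $(\C^n,0)$ maps $f^{-1}(0)$ onto $g^{-1}(0)$.
\end{definition}

No relation between the functions $f$ and $g\circ\varphi$ is required. Let us show what kind of germ has to be dealt with.

\begin{example}
{\rm For $k,d\geq3$, the germ $\sum_{i=1}^k(y_ix_i^{d-1}+y_i^{d+1})$ has an isolated singularity in $\C^{2k}$. Its tangent cone is irreducible and is singular along the $k$-plane $x=0$. The Milnor fiber of the initial form is an affine bundle over $\C^k\setminus\{0\}$. So it has Euler characteristic zero, and its homotopy type does not depend on $d$. Theorem \ref{main} applies to every isolated singularity with this initial form as soon as $d\geq4k-2$.}
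\end{example}

Constructible complexes are bounded and constructible for an algebraic stratification. Coefficient rings contain $\Q$. We refer to \cite{BBD,KS} for perverse sheaves and microsupports. We write $\chi(Q)$ for the function given by the Euler characteristics of the stalks of $Q$, and $\chi(Z;Q)=\int_Z\chi(Q)\,d\chi$.

A constructible complex on $\C^n\setminus\{0\}$ is \emph{monodromic} if its cohomology is locally constant along the $\C^*$-orbits. The monodromy along these orbits is then an automorphism $\alpha$ which commutes with all morphisms \cite{Ver}, and $\chi(Q)$ is a function on $\P^{n-1}$.

Fix a homeomorphism of $\C^n\setminus\{0\}$. By pull-back it gives a second algebraic structure and a second $\C^*$-action. A set, a function or a complex is \emph{bi-conic} if it is constructible and invariant (or monodromic) for both structures. The monodromy for the second action is called $\beta$.

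Let $Q$ be a bi-conic complex and $Z$ a closed bi-conic set. Consider the set $U$ of points near which $Z$ is a rational homology manifold and $Q|_Z$ has locally constant cohomology. By topological triviality along Whitney strata, $U$ is Zariski open and dense in $Z$ for both structures. Starting with $Z=\C^n\setminus\{0\}$ and repeating with $Z\setminus U$, we get a finite partition into the connected components of the sets $U$. We call them the \emph{canonical strata} of $Q$. They are bi-conic and locally irreducible, and they depend only on the cohomology sheaves of $Q$.

\begin{lemma}\label{perverse}
Over a field or a discrete valuation ring, the perverse cohomology sheaves of a bi-conic complex are the same for the two structures. Over a field, so are their simple constituents.
\end{lemma}

\begin{proof}
Let $Z$ be the support and $U$ as above. On $U$ both perverse truncations are the ordinary ones, shifted by the dimension. The truncations on $Z$ are obtained from those on $U$ and on $Z\setminus U$ by direct images, inverse images and cones \cite[1.4]{BBD}. These operations are topological and preserve bi-conic complexes, so we conclude by induction on $\dim Z$. The simple constituents meeting $U$ are intermediate extensions of irreducible local systems. The others are constituents of bi-conic perverse sheaves on $Z\setminus U$.
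\end{proof}

The two actions also define central elements $\alpha,\beta$ in the fundamental group of each canonical stratum.

\begin{lemma}\label{loops}
Let $S$ be a canonical stratum.

1) The number $\chi_S=\chi(S/\C^*)$ is the same for the two actions.

2) Suppose $\chi_S\neq0$. If $\alpha$ and $\beta$ act by scalars on a non-zero local system of vector spaces on $S$, then one scalar is $1$ if and only if the other is. Moreover $\beta=\pm\alpha$ in $H_1(S,\Q)$.
\end{lemma}

\begin{proof}
1) The irreducible components of a closed bi-conic set are the closures of the connected components of the locus where it is a rational homology manifold. So they are bi-conic. Let $Z$ be one of them. By the Gysin sequence and the hard Lefschetz theorem,
$$\dim IH^j(Z)=\dim IH^j(Z/\C^*)-\dim IH^{j-2}(Z/\C^*)\quad\text{for } j<\dim Z.$$
Intersection complexes are topological invariants \cite{GM}. With Poincar\'e duality, this shows that the integral of $\chi(IC_Z)$ over the quotient is the same for both actions. By induction on the support, every bi-conic function, in particular $1_S$, is a combination of the functions $\chi(IC_Z)$.

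2) If $\alpha$ acts trivially, the local system descends to $S/\C^*$, where it has non-zero cohomology because $\chi_S\neq0$. The lowest non-zero group injects into the cohomology of $S$. If $\beta$ acts by a scalar different from $1$, the cohomology of $S$ vanishes. This proves the first assertion, by symmetry.

Apply it to the characters $\zeta^w$, with $w:\pi_1(S)\to\mathbb Z$ and $\zeta\in\C^*$. We get $|w(\alpha)|=|w(\beta)|$ for every $w$, whence $\beta=\pm\alpha$.
\end{proof}

For hypersurface cones, the invariance of the Euler characteristic of the projectivization appears in \cite{FJS}.

\section{The Mellin transform}

Let $\F\supset\C$ be an algebraically closed field and $K$ an algebraically closed extension of $\F(t)$, with a compatible choice of powers $t^s$, $s\in\Q$. An element $\zeta t^s$, with $\zeta\in\F^*$, is said to have \emph{slope} $s$. Let $\cL$ be the rank one local system on $\C^*$ with monodromy $t$. The coordinate of $\C^*$ is $\tau$.

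\begin{definition}
Let $P$ be a constructible complex over $\F$ on $X\times\C^*$, and $\pi$ the projection to $X$. The \textbf{Mellin transform} of $P$ is $\cM(P)=R\pi_*(P\otimes\cL)$. We say that $P$ is \textbf{negligible} if $\cM(P)=0$.
\end{definition}

Write $\psi_0P$ and $\psi_\infty P$ for the unshifted nearby cycles along $\tau=0$ and $\tau=\infty$. Their monodromy eigenvalues lie in $\F$, so after twisting by $\cL$ none is equal to $1$. Hence the extensions of $P\otimes\cL$ to $X\times\P^1$ by zero and by direct image agree, and $\cM(P)=R\pi_!(P\otimes\cL)$. Therefore $\cM$ commutes with direct and inverse images in $X$ and, by Artin vanishing, is exact on perverse sheaves. When $X$ is a point, the negligible complexes are those with locally constant cohomology.

We write $P_x$ for the restriction to $\{x\}\times\C^*$, and $p$ for the projection to $\C^*$. For a complex of vector spaces with an automorphism, let $\nu$ be the Euler characteristic of the part with eigenvalues different from $1$. Define a constructible function on $X$ by
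$$\partial P(x)=\nu((\psi_0P)_x)-\nu((\psi_\infty P)_x).$$
When $X$ is a point we write $\delta P$ for this number. It vanishes if $P$ is negligible.

For a constructible complex $Q$ on $\C^n$, let $\Sp_xQ$ and $\Sp_\infty Q$ be its Verdier specializations at $x$ and at infinity. They are monodromic. If $B$ is a small ball around $y\neq0$, their stalks at $y$ are the cohomology of $x+cB$ for small $c>0$ and of $cB$ for large $c$.

Put $\gamma(\zeta t^s)=s$ if $\zeta\neq1$, $\gamma(t^s)=s-\sgn(s)$, and $\gamma=0$ on the rest of $K^*$. Note that $\gamma(z^{-1})=-\gamma(z)$. For a monodromic $Q$ set
$$J(Q)=\int_{\P^{n-1}}\sum_j(-1)^j\sum_z\gamma(z)\,d\chi(y),$$
where $z$ runs over the eigenvalues of $\alpha$ on $H^j(Q_y)$, with multiplicities.

\begin{lemma}\label{residue}
For $P$ on $\C^n\times\C^*$ we have
$$\partial P(x)=\delta(P_x)+J(\Sp_x\cM P),\qquad
\int_{\C^n}\partial P\,d\chi=\delta(Rp_*P)+J(\Sp_\infty\cM P).$$
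The same formulas hold with $\nu$ replaced by the full Euler characteristic, $\gamma$ by the slope and $\delta$ by zero.
\end{lemma}

\begin{proof}
All the terms are additive, and $Rp_*=Rp_!$ on Grothendieck groups \cite{Lau}. The first formula is clear if $P$ is supported over $x$. So we may assume that $P$ is the extension by zero of a local system on a smooth locally closed set $Y$, not meeting $\{x\}\times\C^*$ in the case of the first formula.

Take a normal crossing compactification of $Y$ mapping to $\P^n\times\P^1$, in which the inverse image of $x$ (for the first formula) is a divisor. For a boundary component $D$, let $D^\circ$ be the complement in $D$ of the other components, and let $N$ be the order of $\tau$ along $D$. By A'Campo's formula \cite{AC75}, only the sets $D^\circ$ contribute to the characteristic polynomials of nearby cycles.

Let $D$ lie over $x$, and let $\mu$ be an eigenvalue of the monodromy around $D$. Its contribution to $\partial P(x)$ is $\chi(D^\circ)$ times $N$ if $\mu\neq1$, and $\chi(D^\circ)$ times $N-\sgn N$ if $\mu=1$. Its contribution to $J$ is $\chi(D^\circ)\sum\gamma(z)$, where $z^c=\mu t^N$ and $c$ is the order along $D$ of the maximal ideal of $x$. These numbers are equal.

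Nearby cycles commute with proper direct images. So $\delta(Rp_!P)-\int\partial P\,d\chi$ is the sum of the same contributions over the components $D$ lying over the hyperplane at infinity. There $\alpha$ is the inverse of a meridian, so this sum is $-J(\Sp_\infty\cM P)$. The variant is proved in the same way.
\end{proof}

In particular $\partial$ is defined on the Grothendieck group modulo negligible objects.

\begin{definition}
Suppose we are given finitely many endomorphisms of $\cM(P)$. We say that $P$ is \textbf{sorted} if each of its perverse cohomology sheaves has a finite filtration whose Mellin transform is stable under these endomorphisms, each of them acting by a scalar on each graded piece.
\end{definition}

For a system of scalars $\kappa$, let $[P]_\kappa$ be the alternating sum of the corresponding graded pieces, modulo negligible objects. Since $\cM$ is exact, two such filtrations have equivalent refinements, so $[P]_\kappa$ is well defined. For the same reason, sorted perverse sheaves are stable under subquotients and extensions compatible with the endomorphisms. So sorted complexes are stable under compatible distinguished triangles, and $[\,\cdot\,]_\kappa$ is additive on them.

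\begin{lemma}\label{sorted}
The complex $P$ is sorted if and only if all the $P_x$ are. In this case $Rp_*P$ is sorted, and $[\,\cdot\,]_\kappa$ commutes with $P\mapsto P_x$ and with $Rp_*$.
\end{lemma}

\begin{proof}
A sorted complex is an iterated extension of complexes on which the action is scalar, and the two functors preserve scalar actions. This gives everything but the ``if'' part.

For that part we may stratify $X$, and assume that $X$ is smooth and connected and that $P$ is a perverse sheaf, topologically locally trivial over $X$. Perverse subsheaves of $P_x[-\dim X]$ which are invariant under $\pi_1(X,x)$ then extend to subsheaves of $P$. For each $\kappa$ there is a largest perverse subsheaf of $P_x[-\dim X]$ on whose Mellin transform the endomorphisms act by $\kappa$. It is invariant, because the endomorphisms commute with the monodromy of $\cM(P)$. If $P\neq0$, it is non-zero for some $\kappa$. We divide by its extension and conclude by induction on the length.
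\end{proof}

\section{Limits on infinitesimal balls}

From now on $n\geq3$, the germs $f$ and $g$ have at most isolated critical points, and $\varphi$ is an ambient bi-Lipschitz equivalence between $V=f^{-1}(0)$ and $V'=g^{-1}(0)$. By finite determinacy we take $f$ and $g$ to be polynomials. Objects attached to $g$ carry a prime.

Let $L_f$ be $f^*\cL[n]$, extended by zero along $V$. The germs $V,V'$ are irreducible, so their local complements have first homology group $\mathbb Z$. Replacing $g(x)$ by $\overline{g(\bar x)}$ and $\varphi$ by $\bar\varphi$ if necessary, we may fix an isomorphism $L_f\cong\varphi^*L_g$ near the origin.

Fix a non-principal ultrafilter $\omega$ on $\N$. Centers, radii and levels will be sequences, up to equality for $\omega$-almost all indices. Constant sequences are \emph{standard}. A set, path or statement is \emph{internal} if it is defined index by index. We write $r\ll r'$ if $r/r'$ tends to $0$ along $\omega$. Two numbers are \emph{comparable} if neither is $\ll$ the other. We will use the \emph{overspill} principle: an internal statement which holds for $r_1\ll r\ll r_2$ holds for $Rr_1\leq r\leq r_2/R$, for some standard $R$.

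We take for $\F$ and $K$ the ultrapowers of $\C$ and of an algebraic closure of $\C(t)$. Given a sequence of complexes $Q_i$ on $X$, let $\Psi(Q_i)$ be the restriction to $X\times\{\omega\}$ of their derived direct image from $X\times\N$ to the product of $X$ with the Stone--\v Cech compactification of $\N$. Equivalently, $\Psi(Q_i)$ is the direct limit over $I\in\omega$ of the derived products $\prod_{i\in I}Q_i$. It has the following properties.

$a)$ Its cohomology on a compact set is the direct limit, over the neighborhoods $U$ of that set, of the ultraproducts of the groups $H^*(U,Q_i)$.

$b)$ If maps $h_i$ converge to $h$ locally uniformly along $\omega$, there is a natural morphism $h^*\Psi(Q_i)\to\Psi(h_i^*Q_i)$. It is an isomorphism when the $h_i$ are homeomorphisms whose inverses also converge.

$c)$ Its microsupport is contained in the limit of the microsupports of the $Q_i$.

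The first two follow from the first description. The third follows from the second one and \cite[Exercise V.7]{KS}.

\begin{definition}
A \textbf{ball} is a pair $b=(a,\rho)$ with $|a|\ll1$ and $0<\rho\ll1$. We write $\cH_b$ for $\Psi$ of the pull-back of $L_f$ by $y\mapsto a+\rho y$. For a \textbf{level} $T>0$, we write $P_{b,T}$ for $\Psi$ of the constant sheaf, shifted by $n$, on
$$\{(y,\tau)\in\C^n\times\C^*:f(a+\rho y)=T\tau\}.$$
\end{definition}

These graphs are the translates of a single one by an algebraic group. The Chow form of the closure of the projectivized conormal variety is therefore a finite sum
$$\sum_{i,j}\rho^iT^jv_{ij}(a),$$
where the $v_{ij}(a)$ are polynomial in $a$ and lie in distinct weight spaces. Call a term \emph{dominant} if its size is comparable to the largest one. The conormal varieties converge to the algebraic cycle defined by the dominant terms. This limit is conic Lagrangian, since the vanishing of the Liouville form passes to limits of cycles. The stalks of $P_{b,T}$ are finite dimensional, by $a)$ and the uniform bound on Betti numbers in semialgebraic families. So $P_{b,T}$ is constructible, by $c)$ and \cite[8.4.1, 8.5.5]{KS}.

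We say that $(\rho,T)$ is \emph{critical} if two dominant terms have different $j$. For a given ball there are finitely many critical levels up to comparability, and we choose one in each class. For a given $a$, the critical pairs form finitely many \emph{walls}: on a wall, $T$ is comparable to $C\rho^\sigma$ for $\rho$ in an interval, and $\sigma\in\Q$ is the \emph{slope} of the wall.

A conic Lagrangian variety which is invariant under a flow annihilates its vector field. A complex with microsupport in it is then locally constant along the orbits \cite[5.4.5]{KS}. If $T$ is not critical, this applies to the dilations of $\tau$, so $P_{b,T}$ is locally constant along $\C^*$ and negligible. On a wall of slope $\sigma$, apart from finitely many classes of $\rho$, the dominant exponents $(i,j)$ are collinear. It then applies to the dilations of $(y,\tau)$ with weights $(1,\sigma)$, and we obtain:

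\begin{lemma}\label{wall}
At a general point of a wall of slope $\sigma$, the complex $\cM(P_{b,T})$ is monodromic and all the eigenvalues of $\alpha$ have slope $\sigma$.
\end{lemma}

\begin{lemma}\label{levels}
We have $\cH_b=\bigoplus_T\cM(P_{b,T})$, the sum being over the critical levels. If $T_0$ is not critical, restricting $L_f$ to $\{|f|\leq T_0\}$, respectively to $\{|f|\geq T_0\}$, induces the projection to the sum over $T\ll T_0$, respectively $T\gg T_0$.
\end{lemma}

\begin{proof}
There are natural morphisms
$$R\pi_!(P_{b,T}\otimes\cL)\longrightarrow\cH_b\longrightarrow R\pi_*(P_{b,T_1}\otimes\cL).$$
The first includes the sections supported where $|f|$ is comparable to $T$. The second restricts sections to where $|f|$ is comparable to $T_1$. The composition is the canonical isomorphism if $T=T_1$, and it is zero if the levels are not comparable. So the sum is a direct summand of $\cH_b$. It remains to see that a germ of cohomology class $\xi$ at a point $x$ vanishes if all its projections do.

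Take standard closed balls $B_1\supset B_2\supset B_3$ of distinct radii around $x$, in the coordinate $y$. We choose them so small that $\xi$ is defined, and its projections vanish, near $B_1$. If $T$ is not critical, $\Psi$ of the restriction of $L_f$ to $\{|f|=T\}$ is the direct image of $P_{b,T}\otimes\cL$ along the circle $|\tau|=1$, which is zero. By $a)$, the restriction maps
$$H^*(B_k\cap\{|f|=T\},L_f)\to H^*(B_{k+1}\cap\{|f|=T\},L_f),\qquad k=1,2,$$
vanish. By overspill they vanish for all $T$ outside the union $A$ of the intervals $[T_1/R,RT_1]$, with $T_1$ critical and $R$ standard.

The class $\xi$ is zero on $B_1\cap\{|f|\in A\}$. So it comes from the compactly supported cohomology of $\R_{>0}\setminus A$ with values in $R|f|_*(L_f|_{B_1})$. Both restrictions are zero on the cohomology sheaves of this direct image, and the Leray spectral sequence has two columns. Hence $\xi$ vanishes on $B_3$. The same argument applies to the two restrictions of $L_f$.
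\end{proof}

For $b=(a,\rho)$, the maps $y\mapsto(\varphi(a+\rho y)-\varphi(a))/\rho$ converge to a bi-Lipschitz homeomorphism $\varphi_b$ of $\C^n$. We pull back by $\varphi_b$ all the objects attached to $g$ and to the ball $(\varphi(a),\rho)$. Put $P_b=\bigoplus_TP_{b,T}$. By $b)$,
$$\cM(P_b)=\cH_b=\cM(P'_b).$$
So $\cH_b$ carries two families of projectors $e_T$ and $e'_{T'}$, which need not commute. The word \emph{sorted} will refer to these endomorphisms. A non-negligible graded piece then has a pair of levels $(T,T')$. We write $[P_b]_+$ and $[P'_b]_+$ for the sums of the classes with $T\ll T'$.

A standard point $x\in\C^n$ is \emph{regular} for $b$ unless $|a+\rho x|\ll\rho$. At most one point is not regular. The Chow form of the conormal variety of $(V-a)/\rho$ is a sum $\sum\rho^iu_i(a)$. Let $i(b,x)$ be its least dominant exponent when the center is $a+\rho x$. We call $i(b,x)+i'(b,x)$ the \emph{complexity} of $(b,x)$. It takes finitely many values.

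We say that $b$ is \emph{flat} if, up to constant factors, the rescalings of $f$ and $g$ converge to non-zero constants or to non-zero linear forms.

\begin{lemma}\label{inner}
Let $x$ be regular for $b=(a,\rho)$. There is a ball $b_1=(a_1,\rho_1)$, with $|a_1-a-\rho x|\ll\rho$ and $\rho_1\ll\rho$, such that:

1) for $\rho_1\ll|c|\ll\rho$, the limits of the conormal varieties of $(V-a_1)/c$ and $(V'-\varphi(a_1))/c$ do not depend on $c$ and are invariant under dilations;

2) either $b_1$ is flat, or every pair $(b_1,y)$ has smaller complexity than $(b,x)$.
\end{lemma}

\begin{proof}
We may assume $x=0$. Put $k=i(b,0)$. For $|z-a|\ll\rho$, the least dominant exponent at the center $z$ is still $k$. Set
$$r_f(z)=\max_{i<k}\left(|u_i(z)|/|u_k(z)|\right)^{1/(k-i)},\qquad r(z)=\max\{r_f(z),r_g(\varphi(z))\},$$
an empty maximum being zero. Then $r(z)\ll\rho$. For $r(z)\ll|c|\ll\rho$ only the exponent $k$ is dominant, and likewise for $g$. This gives 1) for the ball $(z,r(z))$. If $r(z)=0$ for some $z$, we take $a_1=z$ and $\rho_1$ so small that $b_1$ is flat. This is possible because $V$ and $V'$ are smooth outside the origin.

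Otherwise choose $r(a)\ll r_0\ll\rho$. Let $a_1$ minimize $r(z)/(r_0-|z-a|)$ on $|z-a|<r_0$, and let $\rho_1=r(a_1)$. Then $\rho_1\ll r_0-|a_1-a|$. By minimality, $r(a_1+\rho_1y)\geq\rho_1/2$ for every standard $y$. So at this center and radius $\rho_1$ a smaller exponent is dominant for $f$ or for $g$, while no larger exponent is dominant for either.
\end{proof}

\section{The non-unipotent monodromy is conserved}

The next statement is where the geometry at all scales is used.

\begin{proposition}\label{conservation}
Over the set of regular points of any ball $b$, the complexes $P_b$ and $P'_b$ are sorted, and
$$\partial[P_b]_++\partial[P'_b]_+=0.$$
\end{proposition}

\begin{proof}
If $b$ is flat, then up to negligible terms $P_b$ and $P_b'$ are constant sheaves on the graph of a constant or of a linear form. They are sorted and both functions vanish. In general let $x$ be regular for $b$, and take $b_1$ as in Lemma \ref{inner}. We proceed in five steps.

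\medskip
{\it Step 1:} The complexes are sorted.

For $\rho_1\ll c\ll\rho$ the limit conormal variety annihilates the Euler field. So $V$ is transverse to the sphere of radius $c$ around $a_1$. By overspill and Morse theory, the restriction
$$(\cH_b)_x\longrightarrow R\Gamma(\C^n,\cH_{b_1})$$
is an isomorphism. It is the Mellin transform of the sum of the morphisms $(P_{b,T})_x\to Rp_*P_{b_1,T}$ given by $b)$, and likewise for $g$. Hence it commutes with all the projectors, and these morphisms have negligible cones.

By Lemma \ref{sorted}, if all the $(P_{b_1})_y$ are sorted, then so is $(P_b)_x$. Induction on the complexity shows that $(P_b)_x$ is always sorted, hence so is $P_b$ over the regular points. Moreover
\begin{equation}\label{delta}
\delta[(P_b)_x]_+=\delta[Rp_*P_{b_1}]_+,
\end{equation}
and the same holds for $g$.

\medskip
{\it Step 2:} Transport between $b_1$ and $b$.

Choose a Whitney stratification, invariant under dilations, whose conormal spaces contain the limit conormal variety of $(V-a_1)/c$. Let $y\neq0$ and let $B$ be a small standard ball around $y$. Small spheres around $y$ are transverse to the strata. Hence, for $\rho_1\ll|c|\ll\rho$, those of standard radius are transverse to $(V-a_1)/c$. So
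$$W(c)=H^*(a_1+cB,L_f)$$
is a local system in $c$, and for $c>0$ it is the stalk cohomology at $y$ of $\cH_{(a_1,c)}$. By overspill the local system extends to $R\rho_1\leq|c|\leq\rho/R$ with $R$ standard. For large $R$, its fibers at the two ends are the stalks at $y$ of $\Sp_\infty\cH_{b_1}$ and $\Sp_x\cH_b$.

Transport along $c>0$ commutes with restriction to smaller balls. So it identifies the cohomology sheaves of all these complexes on $\C^n\setminus\{0\}$, together with $\alpha$. We write $W$ for the common stalk at $y$.

When $(c,T)$ is not critical for the center $a_1$, let $E(c,T)$ be the projector of $W$ onto the levels $\gg T$. Let $B_0$ be the ball concentric with $B$ of half the radius. By Lemma \ref{levels} and $a)$, the image and the kernel of $E(c,T)$ are the kernels of the restrictions of $W(c)$ to
$$(a_1+cB_0)\cap\{|f|\leq T\}\quad\text{and}\quad(a_1+cB_0)\cap\{|f|\geq T\}.$$
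These subspaces depend internally on $(c,T)$. They do not change when $c$ and $T$ are multiplied by factors tending to $1$, since the limit complexes do not. An internal path can be subdivided, index by index, into such steps. So $E(c,T)$ is constant along internal paths which avoid the walls of $f$. Using $|g\circ\varphi|$ instead of $|f|$, we get the same statement for the projectors $E'(c,T')$ and the walls of $g$.

\medskip
{\it Step 3:} The sign of a stratum.

For $\rho_1\ll c\ll\rho$ the complex $\cH_{(a_1,c)}$ is bi-conic with respect to $\varphi_{(a_1,c)}$. By {\it Step 2}, applied to $f$ and to $g$, the canonical strata on either side do not depend on $c$.

Let $\ell$ be a loop in a canonical stratum $S$. The loops $(\varphi(a_1+c\ell)-\varphi(a_1))/c$ depend continuously on $c$. As the Lipschitz constants are uniform, their limits lie in a fixed compact subset of the union of the strata of $g$ obtained at the same stage as $S$. That union is a neighborhood retract. Hence the stratum $\varphi_{(a_1,c)}(S)$, and the free homotopy class in it of the image of $\ell$, do not depend on $c$.

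Suppose $\chi_S\neq0$. By Lemma \ref{loops} we have $\beta=\eta\alpha$ in $H_1(S,\Q)$, with a sign $\eta$ which we can take independent of $c$. Taking determinants, we see that on an irreducible subquotient of the cohomology sheaves on $S$, the slope of $\beta$ is $\eta$ times the slope of $\alpha$.

Suppose moreover that $\eta=-1$, so that the two scalars are $z=\zeta t^s$ and $z'=\zeta't^{-s}$. We claim that
\begin{equation}\label{flip}
\gamma(z)+\gamma(z')=0.
\end{equation}
Choose a valuation ring of $K$ containing $\F$ and all the $t^s$, in which every $t^s$ reduces to $1$. Mellin transforms come from constructible complexes over $\F[t,t^{-1}]$. So our local system has a lattice over this valuation ring on a dense Zariski open subset of $S$. It then has one on $S$, because $S$ is locally irreducible and the map of fundamental groups is onto. On the reduction of the lattice, $\alpha$ and $\beta$ act by $\zeta$ and $\zeta'$. By Lemma \ref{loops}, $\zeta=1$ if and only if $\zeta'=1$, which gives (\ref{flip}).

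\medskip
{\it Step 4:} We have
\begin{equation}\label{ends}
J(\Sp_x\cM[P_b]_+)+J'(\Sp_x\cM[P'_b]_+)=J(\Sp_\infty\cM[P_{b_1}]_+)+J'(\Sp_\infty\cM[P'_{b_1}]_+),
\end{equation}
where the primed terms are computed in the complex structure of $g$.

The integrands are constant on the canonical strata, so the strata with $\chi_S=0$ do not contribute. Let $\chi_S\neq0$ and $y\in S$. Let $W_z\subset W$ be a generalized eigenspace of $\alpha$, with $z$ of slope $s$. It is stable under all the projectors.

By Lemma \ref{wall}, the restriction of $E$ to $W_z$ does not jump across a general point of a wall of slope different from $s$. So it is constant along the general lines $T=Cc^s$. By the same lemma for $g$ and by {\it Step 3}, the restriction of $E'$ is constant along the general lines $T'=Cc^{\eta s}$. Fix $\rho_1\ll c_0\ll\rho$. On $W_z$, the projectors $e_T$ and $e'_{T'}$ at radius $c_0$ are therefore the projectors of levels $T(c/c_0)^s$ and $T'(c/c_0)^{\eta s}$ at radius $c$. This includes the two ends.

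By {\it Step 1}, the cohomology sheaves of $\cH_{(a_1,c_0)}$ on $S$ have composition series stable under the projectors. Each factor $\cV$ has a degree $j$, levels $T,T'$, and scalars $z,z'$ of slopes $s,\eta s$. The contribution of $S$ to the term $J$ at the end $c$ is
$$\chi_S\sum(-1)^j\,{\rm rk}(\cV)\,\gamma(z),$$
the sum being over the factors with $T(c/c_0)^s\ll T'(c/c_0)^{\eta s}$. Exchanging the roles of $f$ and $g$ in the transport, we find that the contribution to $J'$ is the same sum with $\gamma(z')$ in place of $\gamma(z)$.

If $\eta=1$, the set of factors in these sums is the same at both ends. If $\eta=-1$, the two sums cancel at each end by (\ref{flip}). This proves (\ref{ends}).

\medskip
{\it Step 5:} Conclusion.

By Lemma \ref{residue}, (\ref{delta}) and (\ref{ends}),
$$\partial[P_b]_+(x)+\partial[P'_b]_+(x)=\int\partial[P_{b_1}]_+\,d\chi+\int\partial[P'_{b_1}]_+\,d\chi.$$
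By induction on the complexity, or because $b_1$ is flat, the two integrands are opposite. The Euler integral is computed with compactly supported cohomology, so it is the same in the two structures. The right hand side is therefore zero.
\end{proof}

\section{Large multiplicities are bi-Lipschitz invariants}

\begin{theorem}\label{main}
Let $n\geq3$ and let $f,g:(\C^n,0)\to(\C,0)$ be reduced holomorphic germs which are ambient bi-Lipschitz equivalent. If $f$ has an isolated singularity and $m(f)\geq2n-2$, then $m(g)=m(f)$.
\end{theorem}

Let us first introduce the numbers used in the proof. Take a general flag of affine subspaces $A_0\subset\dots\subset A_{n-1}$ in $\C^n\setminus\{0\}$, with $\dim A_i=i$. For a perverse sheaf $Q$ on $\C^n\setminus\{0\}$, put
$$r_i(Q)=(-1)^{n-i}\chi(A_i;Q),\qquad m_i(Q)=r_i(Q)+r_{i-1}(Q).$$
These numbers depend only on the function $\chi(Q)$. The complex $Q|_{A_i}[i-n]$ is perverse. By the affine Lefschetz theorem, its cohomology relative to the general hyperplane $A_{i-1}$ is concentrated in degree zero. Thus
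\begin{equation}\label{lefschetz}
m_i(Q)\geq0\qquad\text{for }1\leq i\leq n-1.
\end{equation}

We also need integral forms of the Mellin transform. For $\lambda\in\C^*$ let $\cO=\F[[t-\lambda]]$, and regard $\cL$ as a local system over $\cO$. A \emph{lattice} in a perverse sheaf over the fraction field of $\cO$ is a torsion free perverse sheaf over $\cO$ which generates it. Two lattices have an index $[G_1:G_2]$ in the Grothendieck group of perverse sheaves over $\F$; it is the class of $G_1/G_2$ when $G_2\subset G_1$. We order this group by declaring the classes of perverse sheaves to be $\geq0$.

Let $P$ be perverse on $X\times\C^*$. Extend $P\otimes\cL$ to $X\times\P^1$ by zero at $\tau=0$ and by direct image at $\tau=\infty$, and call $G(P)$ the direct image on $X$. Define $G^\vee(P)$ by exchanging $0$ and $\infty$. Each of these functors is both an $R\pi_*$ and an $R\pi_!$ for an affine map. By Artin vanishing they are exact modulo $t-\lambda$. Hence they are exact, and $G(P)$, $G^\vee(P)$ are lattices in $\cM(P)$.

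The cones of the maps from $R\pi_!(P\otimes\cL)$ to $G^\vee(P)$ and to $G(P)$ are the parts of $\psi_0P[-1]$ and of $\psi_\infty P[-1]$ on which the monodromy along the positive $\tau$-circle has eigenvalue $\lambda^{-1}$. On them $t$ acts as the inverse of this monodromy. So, setting $D_\lambda(P)=[G^\vee(P):G(P)]$, we have
\begin{equation}\label{index}
\sum_\lambda D_\lambda(P)=[\psi_0P[-1]]-[\psi_\infty P[-1]],\qquad
\chi\Big(\sum_{\lambda\neq1}D_\lambda(P)\Big)=-\partial P.
\end{equation}

\begin{proof} (of Theorem \ref{main})

Smoothness of a hypersurface is an embedded topological invariant \cite{AC73,Le}, so $g$ also has an isolated singularity. Suppose that the multiplicities differ. Exchanging the germs if necessary, we have $d=m(f)>m(g)$ and $d\geq2n-2$. We use the ball $b=(0,\varepsilon)$, and all the sheaves are restricted over $\C^n\setminus\{0\}$. We reach a contradiction in five steps.

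\medskip
{\it Step 1:} A summand with Euler characteristic zero.

The vectors $v_{ij}(0)$ are standard, so the critical levels are of the form $\varepsilon^s$, with $s\in\Q$. Write $P_s$ for $P_{b,\varepsilon^s}$. If $s=N/c$, then by $a)$ it is obtained by extension of scalars from the nearby cycles at $u=0$ of the constant sheaf on
$$\{(y,\tau,u):f(u^cy)=u^N\tau,\ u\tau\neq0\}.$$
So $P_s$ is perverse. It is zero for $s<d$.

By Lemma \ref{wall}, the decomposition of $\cH_b$ by levels of $f$ is its decomposition by slopes of $\alpha$. The same holds for $g$ and $\beta$. Since $\alpha$ and $\beta$ commute,
$$\cH_b=\bigoplus\cH_{s,s'},\qquad s\geq d,\quad s'\geq m(g).$$
Call a pair $(s,s')$ \emph{positive} if $s>s'$, and let $\cH_+$ be the sum over the positive pairs. At a general point $\cH_b$ has rank one and slopes $(d,m(g))$. On a canonical stratum with $\chi_S\neq0$ we have $s'=\pm s$ by Lemma \ref{loops}, hence $s'=s$. Therefore
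\begin{equation}\label{zero}
r_0(\cH_+)=1,\qquad\chi(\P^{n-1};\cH_+)=0.
\end{equation}

Call a simple constituent of $P_b$ or $P'_b$ \emph{positive} if it is not negligible and its Mellin transform has a positive pair of slopes. Since these sheaves are sorted, every non-negligible constituent has a single pair of slopes. Let $\Delta$ be the sum of the $D_\lambda(P)$ over $\lambda\neq1$ and over the positive constituents $P$ of $P_b$. Define $\Delta'$ in the same way for $g$. Proposition \ref{conservation} and (\ref{index}) give
\begin{equation}\label{sum}
\chi(\Delta)+\chi(\Delta')=0.
\end{equation}

\medskip
{\it Step 2:} A lattice with two filtrations.

Fix $\lambda\neq1$ and let $\cN$ be the Verdier specialization of $L_f$ at the origin, with coefficients in $\cO$. Apply $b)$ with coefficients in $\C[t]_{(t-\lambda)}$, whose ultrapower maps to $\cO$ by Taylor expansion. We find that $\varphi_b$ identifies $\cN$ with $\cN'$.

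We claim that $\cN$ has a filtration with graded pieces $G(P_s)$, by increasing $s$, and another with graded pieces $G^\vee(P_s)$, by decreasing $s$.

In this argument $\varepsilon$ is an ordinary positive parameter tending to zero. Let $B$ be a small closed ball around a point $x\neq0$. In each gap between the critical levels, the limit conormal variety of the graph is fixed and annihilates $\partial/\partial\tau$. For small $B$ it contains no covector conormal to $\partial B$. Hence, for consecutive critical exponents $s_1<s_2$, the function $f(\varepsilon y)$ on $B$ is a locally trivial fibration over
$$R\varepsilon^{s_2}\leq|f|\leq\varepsilon^{s_1}/R,$$
for large $R$ and small $\varepsilon$. Below the last critical level it is a fibration over a whole disc, since $V$ is smooth outside the origin.

Choose a rational exponent $\sigma$ in each gap, including the two unbounded ones. Filter $L_f$ by its extensions by zero from the open sets $\{|f|>\varepsilon^\sigma\}$. Consider the graded piece containing the level $\varepsilon^s$. Push it forward by $(y,\log|\tau|)$, where $\tau=f/\varepsilon^s$, to $(\C^n\setminus\{0\})\times[-\infty,+\infty]$, and take nearby cycles as $\varepsilon\to0$. Over $\R$ we get the direct image of $P_s\otimes\cL$. By the fibration property, it is extended by zero at $-\infty$ and by direct image at $+\infty$. As nearby cycles commute with proper direct images, this piece specializes to $G(P_s)$. In the same way the open sets $\{|f|<\varepsilon^\sigma\}$ give the pieces $G^\vee(P_s)$.

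In both filtrations the piece above all the critical levels is zero. The piece below them is also zero, because a disc has no cohomology with values in $\cL$ extended by zero at the center, and neither has its boundary circle, $t-1$ being a unit of $\cO$. This proves the claim.

So $\cN$ is a lattice. Over the fraction field of $\cO$ it decomposes according to the slopes of $\alpha$ and $\beta$, and we keep the notation $\cH_{s,s'}$ for the summands. As the graded pieces are torsion free, the two filtrations are induced by this decomposition. The same holds for $g$. By Lemma \ref{perverse}, kernels and cokernels of maps between bi-conic perverse sheaves can be computed in either structure.

\medskip
{\it Step 3:} We have $m_i(\Delta)\leq0$.

Keep $\lambda\neq1$ fixed. Given a total order $o$ on the pairs $\iota=(s,s')$, let $\cN_\iota$ be the projection to $\cH_\iota$ of $\cN\cap\bigoplus_{\kappa\leq\iota}\cH_\kappa$. Put
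$$\mu(o)=\sum_{\iota\ {\rm positive}}[\cN_\iota:\cN\cap\cH_\iota].$$
Two consecutive pairs $\iota,\kappa$ determine a lattice $G\subset\cH_\iota\oplus\cH_\kappa$, and
$$\pr_\iota G/(G\cap\cH_\iota)\cong\pr_\kappa G/(G\cap\cH_\kappa).$$
So exchanging them does not change $\mu$ if both or neither are positive. Moving a positive pair ahead of a non-positive one can only decrease $\mu$. This is the usual exchange argument for submodular functions.

Let $o$ be an order by increasing $s$, with the positive pairs first in case of a tie. Let $o'$ be an order by increasing $s'$, with the positive pairs last in case of a tie. Suppose a positive pair $(s_1,s_1')$ precedes a non-positive pair $(s_2,s_2')$ in $o$. Then $s_1'<s_1\leq s_2\leq s_2'$, so it also precedes it in $o'$. Passing from $o$ to $o'$ by a shortest sequence of exchanges, and denoting reversed orders by a bar, we get
$$\mu(o')\leq\mu(o),\qquad\mu(\bar o')\geq\mu(\bar o).$$

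A composition series of $P_s$ filters $G(P_s)$, with graded pieces $G(P)$. For a positive constituent $P$, the corresponding graded piece of $G(P_s)\cap\cH_+$ is contained in $G(P)$, and that of the projection $\pr_+G(P_s)$ to $\cH_+$ contains $G(P)$. The same is true for $G^\vee$ and for $g$. With {\it Step 2} this gives
\begin{align*}
\sum_{P\ {\rm positive}}D_\lambda(P)&\leq\sum_s[\pr_+G^\vee(P_s):G(P_s)\cap\cH_+]=\mu(\bar o)-\mu(o)\\
&\leq\mu(\bar o')-\mu(o')=\sum_{s'}[G^\vee(P'_{s'})\cap\cH_+:\pr_+G(P'_{s'})]\\
&\leq\sum_{P'\ {\rm positive}}D_\lambda(P').
\end{align*}
The constituents of the reduction of a lattice do not depend on the lattice. So all these indices are combinations of simple constituents of $\cN/(t-\lambda)\cN$. By Lemma \ref{perverse} these are perverse for both structures, and the inequalities have the same meaning in both.

Summing over $\lambda\neq1$, we get $\Delta'-\Delta\geq0$. By (\ref{sum}) and (\ref{lefschetz}),
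$$2m_i(\Delta)=-m_i(\Delta'-\Delta)\leq0.$$

\medskip
{\it Step 4:} For a non-negligible simple constituent $P$ of $P_s$, we have
$$m_i(D_1(P))\leq i\,m_i(\cM P).$$

Let $\Theta(P)$ be the unipotent part of $\psi_0P[-1]$. The sheaf $\Theta(P_s)$ is obtained from the constant sheaf on a smooth variety of dimension $n+1$ by taking nearby cycles twice. So it comes from a mixed Hodge module \cite{Sai}. Nearby cycles commute with duality up to a Tate twist, and they raise by at least one the lowest index of the Hodge filtration of a right $\mathcal D$-module. Hence the dual of $\Theta(P_s)$ is $\Theta(P_s)(n-1)$, and its Hodge filtration vanishes in degrees below $-(n-1)$.

A simple constituent with support of dimension $e$ is therefore generically a variation of Hodge structure whose types $(k,l)$ satisfy $0\leq k\leq n-1-e$. The logarithm of the monodromy is a morphism $\Theta(P_s)\to\Theta(P_s)(-1)$. The constituents of the image of its $i$-th power also satisfy $k\geq i$, and so $e<n-i$. It follows that $(t-1)^i\Theta(P)$ has support of dimension less than $n-i$. This support does not meet $A_i$.

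Now take $\lambda=1$. The cokernel of $G^\vee(P)\to\Theta(P)$ embeds in ${}^pH^1R\pi_!(P\otimes\cL)$, whose reduction is ${}^pH^1R\pi_!P$. If the latter were non-zero, adjunction would embed the simple sheaf $P$ in a perverse sheaf pulled back by $\pi$, and $P$ would be negligible. So $G^\vee(P)\to\Theta(P)$ is onto. By (\ref{lefschetz}),
$$m_i(D_1(P))\leq m_i(\Theta(P))\leq m_i\big(G^\vee(P)/(t-1)^i\big)=i\,m_i(\cM P).$$

\medskip
{\it Step 5:} The linear sections of $\cH_+$ grow.

Let $P$ be a positive constituent of $P_s$ and $Q=\cM P$. By transversality, $\Sp_\infty(Q|_{A_i})$ is the restriction of $Q$ to the direction of $A_i$. The eigenvalues of $\alpha$ have slope $s\neq0$, so the link at infinity of $A_i$ has no cohomology with values in $Q$. Hence $H^*_c(A_i,Q)=H^*(A_i,Q)$, and Artin vanishing gives $r_i(Q)\geq0$.

Nearby cycles commute with restriction to the general subspace $A_i$. So the last assertion of Lemma \ref{residue}, applied on $A_i$, gives
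$$\chi(A_i;\psi_0P)-\chi(A_i;\psi_\infty P)=s\,\chi(\P^{i-1};Q),$$
where $\P^{i-1}\subset\P^{n-1}$ is general and $\P^{-1}$ is empty. Since $Q$ is monodromic,
\begin{equation}\label{sections}
\chi(\P^j;Q)-\chi(\P^{j-1};Q)=\chi(A_j;Q).
\end{equation}
With (\ref{index}) we obtain
$$m_i\Big(\sum_\lambda D_\lambda(P)\Big)=s\,r_{i-1}(Q)\geq d\,r_{i-1}(Q).$$

Put $r_i=r_i(\cH_+)$ and sum over the positive constituents. By {\it Steps 3} and {\it 4},
\begin{equation}\label{growth}
d\,r_{i-1}\leq i\,(r_i+r_{i-1})\qquad\text{for }1\leq i\leq n-1.
\end{equation}
Since $d\geq2n-2$ and $r_0=1$, this yields
$$0<r_0<r_1<\dots<r_{n-2}\leq r_{n-1}.$$
As $n\geq3$, the alternating sum $r_{n-1}-r_{n-2}+r_{n-3}-\cdots$ is positive. By (\ref{sections}) it is equal to $-\chi(\P^{n-1};\cH_+)$, which is zero by (\ref{zero}). This contradiction proves the theorem.
\end{proof}

\begin{remark}
{\rm 1) Inequality (\ref{growth}) plays for the summand $\cH_+$ the role of B. Teissier's inequality $\mu^{(i)}\geq(m-1)\mu^{(i-1)}$ between the Milnor numbers of general linear sections \cite{Tei}. The factor $i$ comes from the Jordan blocks for the eigenvalue $1$, about which Proposition \ref{conservation} says nothing. It is the only reason for the bound $2n-2$.

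2) The Lipschitz condition enters in Proposition \ref{conservation}, through the fact that $\varphi$ preserves the radii of all balls up to bounded factors. The hypothesis of isolated singularities is used to end the induction in Lemma \ref{inner}, and to discard the lowest piece of the filtrations in {\it Step 2} above.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC73} N. A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973).

\bibitem{AC75} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).

\bibitem{AIKL} T. Asano, Y. Ike, C. Kuo and W. Li, \emph{$C^0$-rigidity of Legendrians and coisotropics via sheaf quantization}, arXiv:2510.01746.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BFSV} L. Birbrair, A. Fernandes, J.E. Sampaio and M. Verbitsky, \emph{Multiplicity of singularities is not a bi-Lipschitz invariant}, Math. Ann. 377 (2020).

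\bibitem{FJS} A. Fernandes, Z. Jelonek and J.E. Sampaio, \emph{Proof of the metric Arnold's corank problem}, arXiv:2509.03447.

\bibitem{FS} A. Fernandes and J.E. Sampaio, \emph{Multiplicity of analytic hypersurface singularities under bi-Lipschitz homeomorphisms}, J. Topol. 9 (2016).

\bibitem{FFS} J. Fern\'andez de Bobadilla, A. Fernandes and J.E. Sampaio, \emph{Multiplicity and degree as bi-Lipschitz invariants for complex sets}, J. Topol. 11 (2018).

\bibitem{FP} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).

\bibitem{FSS} J. Fern\'andez de Bobadilla, J. Snoussi and M. Spivakovsky, \emph{Equisingularity in one parameter families of generically reduced curves}, arXiv preprint, 2014.

\bibitem{GL} O. Gabber and F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

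\bibitem{GM} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983).

\bibitem{Hal} I. Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. London Math. Soc. 109 (2014).

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Lau} G. Laumon, \emph{Comparaison de caract\'eristiques d'Euler--Poincar\'e en cohomologie $\ell$-adique}, C. R. Acad. Sci. Paris 292 (1981).

\bibitem{Le} D.T. L\^e, \emph{Topologie des singularit\'es des hypersurfaces complexes}, Ast\'erisque 7--8 (1973).

\bibitem{OAI} OpenAI, \emph{Ambiently homeomorphic isolated hypersurfaces of multiplicities two and three} and \emph{Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five}, preprints, github.com/openai/math, 2026.

\bibitem{Sab} C. Sabbah, \emph{Modules d'Alexander et $\mathcal D$-modules}, Duke Math. J. 60 (1990).

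\bibitem{Sai} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{Sam16} J.E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016).

\bibitem{Sam26} J.E. Sampaio, \emph{The metric Zariski multiplicity conjecture in dimension 4}, arXiv:2610.41954.

\bibitem{Tei} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).

\bibitem{Ver} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

\bibitem{Zar} O. Zariski, \emph{Some open questions in the theory of singularities}, Bull. Amer. Math. Soc. 77 (1971).

\end{thebibliography}

\end{document}
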